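# $p$-divisible groups, crystalline lattices and valuation rings

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction
2. Preliminaries
3. Differentials and Galois cocycles
4. Crystalline lattices and prismatic $F$-crystals
5. $p$-divisible groups and finite group schemes

# 1. Introduction

Throughout, $p$ is a prime, possibly $2$, and $V$ is a valuation ring, separated and complete for the $p$-adic topology, in which $p$ is neither zero nor a unit. Nothing is assumed about the rank of $V$, its value group or its residue field. The fraction field $K=V[1/p]$ is complete for an absolute value with $|p|=p^{-1}$. Its ring of integers $\mathcal O_K$ is the localization of $V$ at the prime of height one, and $p\mathcal O_K\subset V$. We choose an algebraic closure $\overline K$, with completion $C$ and Galois group $G_K$. We write $A_{\rm crys}$, $B_{\rm crys}=A_{\rm crys}[1/t]$ and $B_{\rm dR}^+$ for Fontaine's rings attached to $\mathcal O_C$. Group schemes are commutative.

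We prove, over every such $V$, Fontaine's conjecture that crystalline representations with weights in $\{0,1\}$ come from $p$-divisible groups. We deduce it from a classification of crystalline lattices of arbitrary weights.

When $V$ is discrete with perfect residue field $k$ and $p\ne2$, Breuil [Br] classified the $p$-divisible groups over $V$, and he proved the conjecture for $k\subseteq\overline{\mathbf F}_p$. Kisin [Ki] proved it for all $p$ and all perfect $k$. Imperfect residue fields were treated by Brinon and Trihan [BT] and by Gao [Ga]. Bhatt and Scholze [BS2] then showed, for discrete $V$ with perfect residue field, that crystalline lattices of all weights are the same as prismatic $F$-crystals. Versions over smooth and regular bases are in [GRe], [DLMS] and [Gu]. At the opposite extreme, the case $K=C$ is due to Scholze and Weinstein [SW1] for $p$-divisible groups, and to Fargues in all weights (see [SW2]). Classifications of $p$-divisible groups by prismatic objects now exist over very general bases ([AL], [MM]). To my knowledge, the corresponding Galois representations had not been characterized over a general valuation ring.

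For a non-discrete valuation, the isocrystal of a $p$-divisible group need not come from the residue field, even when this field is $\overline{\mathbf F}_p$ (5.2.2). We therefore use Faltings' form of the definition [Fa]. A *crystalline lattice* over $V$ consists of a finite free $\mathbf Z_p$-representation $T$ of $G_K$, an $F$-isocrystal $\mathcal E$ on $V/p$, and an isomorphism
$$\iota:T\otimes B_{\rm crys}\simeq\mathcal E(A_{\rm crys})[1/t]$$
compatible with $G_K$ and Frobenius. It has Hodge–Tate weights (2.1). If $V$ is discrete with perfect residue field, this is Fontaine's notion. Our main result is (cf. Theorem 5.1.1):

THEOREM 1.1. *The category of $p$-divisible groups over $V$ is equivalent to the category of crystalline lattices over $V$ with weights in $\{0,1\}$. The representation attached to a $p$-divisible group is its Tate module.*

For weights in $\{0,1\}$ and a constant isocrystal over $\mathcal O_K/p$, the existence of the group can be read off from the description of Rapoport–Zink spaces in [SW1]. Theorem 1.1 follows from the next result, in which the weights are arbitrary (cf. Theorem 4.4.1):

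THEOREM 1.2. *The category of prismatic $F$-crystals in vector bundles over $V$ is equivalent to the category of crystalline lattices over $V$.*

In general $T$ does not determine $(\mathcal E,\iota)$; think of $K=C$. It does for a large class of fields, which contains all discretely valued fields and, for instance, the completed maximal tame extension of $\mathbf Q_p$ (cf. Theorem 5.2.1):

THEOREM 1.3. *Suppose that $V=\mathcal O_K$ and that the torsion of $\Omega^1_{\mathcal O_K/\mathbf Z_p}$ is killed by a power of $p$. Then $(T,\mathcal E,\iota)\mapsto T$ is fully faithful. Hence the Tate module identifies $p$-divisible groups over $\mathcal O_K$ with the full subcategory of those $\mathbf Z_p$-representations of $G_K$ which are crystalline with weights in $\{0,1\}$.*

For finite group schemes we obtain (cf. Corollary 5.1.2):

COROLLARY 1.4. *A finite $G_K$-module of $p$-power order extends to a finite flat group scheme over $V$ if and only if it is the cokernel of an isogeny of crystalline lattices over $V$ with weights in $\{0,1\}$.*

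Like [BS2], we construct a module over $A_{\rm inf}$ and descend it. The isocrystal supplies a descent datum which could have a pole along the Hodge–Tate divisor and could have unbounded denominators.

The absence of a pole is a form of Griffiths transversality, which is not among our hypotheses. We deduce it from a statement about Galois cocycles (3.3.1), proved by mapping a disc to $\operatorname{Spa}K$. For discrete valuations this statement goes back to the computations of Tate [Ta] and Hyodo [Hy]. Closely related computations for non-discrete valuations are due to Iovita and Zaharescu [IZ] and to He [He], who also uses the results of Gabber and Ramero on differentials.

Boundedness is proved in [BS2] with the Beilinson fibre sequence, and in [DL] by a study of explicit rings. We use an elementary growth estimate, valid over any prism whose reduction is $p$-torsion-free (4.3.1).

Theorem 1.1 cannot hold over all regular bases, since purity holds for crystalline local systems [Gu] and fails for $p$-divisible groups [VZ]. We do not treat semistable representations, and we do not determine all the fields for which the conclusion of Theorem 1.3 holds.

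# 2. Preliminaries

We define the categories, the covering used for descent, and the functor of Theorem 1.2.

2.1. *Crystalline lattices.* A *thickening* is a triple $(B,J,x)$ where:

- $B$ is a $p$-complete, $p$-torsion-free ring;
- $J$ is an ideal containing $p$, with $y^n/n!\in J$ for $y\in J$ and $n\geq1$;
- $x:V/p\to B/J$ is a ring homomorphism.

Morphisms are the ring maps respecting $J$ and $x$. For example, $(V,(p))$ and $A_{\rm crys}$ are thickenings.

An *isocrystal* $\mathcal E$ assigns to each thickening a finite projective $B[1/p]$-module $\mathcal E(B)$, compatibly with base change. Put $\mathrm{Frob}^*\mathcal E(B,J,x)=\mathcal E(B,J,x\circ\mathrm{Frob})$. An *$F$-isocrystal* is an isocrystal with an isomorphism $\varphi_{\mathcal E}:\mathrm{Frob}^*\mathcal E\simeq\mathcal E$. If an endomorphism $\varphi$ of $B$ preserves $J$ and satisfies $\varphi\circ x=x\circ\mathrm{Frob}$, then $\varphi_{\mathcal E}$ gives $\varphi^*\mathcal E(B)\simeq\mathcal E(B)$.

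*Definition* 2.1.1. A *crystalline lattice* is a triple $(T,\mathcal E,\iota)$, where $T$ is a finite free $\mathbf Z_p$-module with a continuous action of $G_K$, $\mathcal E$ is an $F$-isocrystal, and $\iota:T\otimes B_{\rm crys}\simeq\mathcal E(A_{\rm crys})[1/t]$ is a $B_{\rm crys}$-linear isomorphism commuting with $G_K$ and $\varphi$. A morphism is a pair of morphisms $T\to T'$, $\mathcal E\to\mathcal E'$ compatible with $\iota$ and $\iota'$.

Let $\varpi\in C^\flat$ be a system of $p$-power roots of $p$, and put $\xi=p-[\varpi]$. Through $\iota$, the modules
$$\Lambda=T\otimes B_{\rm dR}^+,\qquad \Xi=\mathcal E(A_{\rm crys})\otimes B_{\rm dR}^+$$
are $G_K$-stable lattices in the same $B_{\rm dR}$-vector space. The *weights* are the integers $w_a$ such that, for some basis $(e_a)$ of $\Xi$, the family $(\xi^{w_a}e_a)$ is a basis of $\Lambda$. The lattice attached to $\mu_{p^\infty}$ has weight $1$.

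2.2. *The covering.* We use the following theorem of Gabber and Ramero [GR, 6.5.8]: the cotangent complex of an extension of valuation rings of characteristic zero is concentrated in degree $0$. Modules over a valuation ring have flat dimension at most $1$, so $V$ is quasi-syntomic.

Choose an extension of $V$ to $\overline K$, with $p$-adic completion $C^+\subset\mathcal O_C$. Then $V\to C^+$ is a quasi-syntomic cover and $C^+$ is perfectoid. Let $S^j$ be the completed $(j+1)$-fold tensor power of $C^+$ over $V$. It is $p$-torsion-free and quasiregular semiperfectoid. For $g\in G_K$, define
$$s_g:S^1\to\mathcal O_C,\qquad a\otimes b\mapsto a\,g(b).$$

Let $\Delta^j$ be the initial prism over $S^j$. Thus $\Delta^0=W(C^{+\flat})$, with ideal $(\xi)$. The ideal of $\Delta^j$ is generated by any pullback $d$ of $\xi$, and $\Delta^j/d$ is $p$-torsion-free [BS1, §7].

A *Frobenius module* over a prism $(B,(d))$ is a finite projective $B$-module $M$ with an isomorphism $\varphi_M:\varphi^*M[1/d]\simeq M[1/d]$. By [BS2, §2], a prismatic $F$-crystal over $V$ is the same as a Frobenius module $M$ over $\Delta^0$ with a Frobenius-equivariant descent datum $p_2^*M\simeq p_1^*M$ over $\Delta^1$.

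A Frobenius module $M$ over $W(\mathcal O_C^\flat)$ or over $\Delta^0$ has an étale realization $T(M)=(M\otimes W(C^\flat))^{\varphi=1}$. So a Frobenius module $H$ over $\Delta^1$ gives lattices $T(s_g^*H)$, and a $\varphi$-invariant $\alpha\in H$ gives elements $\alpha(g)\in T(s_g^*H)$.

LEMMA 2.2.1. *If $\alpha(g)\in pT(s_g^*H)$ for all $g\in G_K$, then $\alpha\in pH$. In particular, $\alpha=0$ if all the $\alpha(g)$ vanish.*

*Proof.* By [BS2, Corollaries 3.7 and 3.8], the $\varphi$-invariants of $H[1/d]^\wedge_p$ are the sections of a $\mathbf Z_p$-local system on the generic fibre of $\operatorname{Spf}S^1$. A rank one point of this generic fibre is given by two continuous embeddings of $C$ in a complete field which agree on $K$. They differ by an element of $G_K$, so the point is some $s_g$.

The section $\alpha$ therefore vanishes modulo $p$ at all rank one points, hence everywhere. Thus $\alpha\in pH[1/d]^\wedge_p$. We conclude because $d$ is a nonzerodivisor on $H/p$. $\square$

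The $p$-torsion-free ring $A_{\rm crys}(S^j)$ is the completed divided power envelope of $W(S^{j\flat})\to S^j/p$. It maps uniquely to every thickening equipped with a map from $S^j/p$. It is also the $p$-completed derived de Rham cohomology of $S^j$. Its Hodge filtration $F^\bullet$ is the completed divided power filtration defined by the kernel of $A_{\rm crys}(S^j)\to S^j$, and
$$\mathrm{gr}^nA_{\rm crys}(S^j)=\big(\textstyle\bigwedge^nL_{S^j/\mathbf Z_p}\big)^\wedge_p[-n]$$
(see [Bh, §3], [BMS2, §8]). We put $R^j=A_{\rm crys}(S^j)[1/p]$, with the induced filtration. In particular $R^0/F^n=B_{\rm dR}^+/\xi^n$.

2.3. *The rings $B\langle f/p\rangle$.* Let $(B,(d))$ be a prism with $B/d$ $p$-torsion-free. If $f\equiv d^m \bmod p$ with $m\ge1$, let $B\langle f/p\rangle$ be the $p$-adic completion of $B[f/p]$. This $p$-torsion-free ring depends only on $m$.

LEMMA 2.3.1. *Let $D=B\langle f/p\rangle$.*

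(1) *The elements $f$ and $d$ are nonzerodivisors in $D$, and $D[1/p]/d^k=(B/d^k)[1/p]$ for all $k$. In particular $B\to D$ is injective.*

(2) *If $y\in D[1/p]$ and $fy\in D$, then $py\in D$.*

(3) *One has $B=\varprojlim_nB\langle d^{p^n}/p\rangle$.*

*Proof.* The sequences $(p,f)$ and $(f,p)$ are regular in $B$. Hence $B[f/p]=B[z]/(pz-f)$, and
$$B[f/p]/f=B/f\ \oplus\ \bigoplus_{i\ge1}B/(f,p)\cdot z^i .$$
This module is $p$-complete, and its $p$-power torsion is killed by $p$. Completing, we see that $f$ is a nonzerodivisor in $D$ and that $D/f$ is the same module.

This gives (2), because the class of $fy$ in $D/f$ is $p$-power torsion. Taking $f=d^m$ gives (1) for $k=1$, and then for all $k$ by dévissage.

For (3), the reduction of $B\langle d^{p^n}/p\rangle$ modulo $p$ is $B/(p,d^{p^n})[z_n]$, and the transition maps kill $z_{n+1}$. The derived limit of these reductions is therefore $B/p$. We conclude by derived $p$-completeness. $\square$

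Put $D^j=\Delta^j\langle d/p\rangle$. With the ideal $(p)$ and the map $S^j\to\Delta^j/d\to D^j/p$, this is a thickening, and the Frobenius of $\Delta^j$ extends to it.

There is thus a natural map $A_{\rm crys}(S^j)\to D^j$. By the universal property, its composite with $D^j\to\Delta^j/d$ factors through $S^j$. So $F^1$ maps into $dD^j[1/p]$. By continuity, we obtain maps
$$R^j/F^n\longrightarrow D^j[1/p]/d^n\qquad(n\geq1).\tag{2.3.2}$$

2.4. *The realization functor.* We recall the crystalline realization (cf. [BS2, §4]) in a convenient form.

Let $(B,J,x)$ be a thickening. For $y\in J$, the Teichmüller lift $[y^p]$ lies in $pW(B)$: it is $p$ times the element of $W(J)$ with divided ghost components $y^{p^{n+1}}/p^{n+1}$ (see [Zi, §1.4]). Hence the Frobenius $F$ of $W(B)$ induces a ring map $B/J\to W(B)/p$. This makes $(W(B),(p))$ a prism over $V/p$.

To a prismatic $F$-crystal $\mathcal M$ we attach the $F$-isocrystal
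$$\mathcal E(B)=\mathcal M(W(B))\otimes_{W(B)}B[1/p],$$
with Frobenius induced by that of $\mathcal M$.

Suppose that $(A,I)$ is a prism over $V$, and that a map $A\to B$ sends $I$ into $J$ and induces $x$. Its $\delta$-lift $A\to W(B)$, followed by $F$, is a map of prisms over $V$. The composite of this map with $W(B)\to B$ is $A\xrightarrow{\varphi}A\to B$. Consequently
$$\mathcal E(B)=\varphi^*\mathcal M(A)\otimes_AB[1/p].\tag{2.4.1}$$

Take $A=W(\mathcal O_C^\flat)$, $M=\mathcal M(A)$ and $T=T(M)$. The group $G_K$ acts continuously on $T$ by [BS2, §3]. Let $\varepsilon$ be a system of primitive $p$-power roots of unity and $\mu=[\varepsilon]-1$. By [BMS1, Lemma 4.26],
$$T\otimes A[1/\mu]=\varphi^*M[1/\mu].\tag{2.4.2}$$
Together with (2.4.1), this defines $\iota$. We have constructed a functor $\mathcal M\mapsto(T,\mathcal E,\iota)$.

LEMMA 2.4.3. *Let $\mathcal E,\mathcal E'$ be $F$-isocrystals. A map $f:\mathcal E(D^0)\to\mathcal E'(D^0)$ which commutes with $\varphi$ and with the descent data over $D^1$ comes from a unique morphism $\mathcal E\to\mathcal E'$.*

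*Proof.* Let $\mathcal H$ be the $F$-isocrystal of homomorphisms. Prisms over $V/p$ are thickenings, and $\mathcal H$ is a sheaf on the prismatic site of $V/p$. Let $P^j$ be the initial prism over $S^j/p$. Then $P^0$ covers the final object of that site, with self-product $P^1$. The maps $\Delta^j\to P^j$ extend to $D^j$. So $f$ defines a section $f'$ of $\mathcal H$ on this site.

For any thickening, the projection $W(B)\to B$ is a morphism to $(B,J,x\circ\mathrm{Frob})$. A $\varphi$-invariant section $\tilde f$ extending $f$ must therefore be given by
$$\tilde f(B)=\varphi_{\mathcal H}\big(f'(W(B))\otimes1\big).$$
Conversely, this formula defines a section. The composite $D^0\to P^0\to W(D^0)\to D^0$ is $\varphi$, so $\tilde f(D^0)=\varphi_{\mathcal H}(\varphi^*f)=f$. Hence $\tilde f$ restricts to $f'$ on prisms, and the formula then says that $\tilde f$ is $\varphi$-invariant. $\square$

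# 3. Differentials and Galois cocycles

We show that a cocycle in $\mathrm{gr}^nR^1$ is determined by its values on $G_K$.

3.1. *The cyclotomic extension.* For a rank one valued field $L$ over $\mathbf Q_p$, put $\Omega_L=\Omega^1_{\mathcal O_L/\mathbf Z_p}$. Let $\Omega_L^t$ be its torsion submodule and $\Omega_L^f=\Omega_L/\Omega_L^t$, a flat module. By the theorem of Gabber and Ramero, an extension $L\subset L'$ gives an exact sequence
$$0\to\Omega_L\otimes\mathcal O_{L'}\to\Omega_{L'}\to\Omega_{L'/L}\to0,$$
where $\Omega_{L'/L}=\Omega^1_{\mathcal O_{L'}/\mathcal O_L}$. A module is called *bounded* if a power of $p$ kills it.

We use Ax's theorem [Ax] in the following form. Let $L/K$ be algebraic, and let $z\in C$ satisfy $|gz-z|\le\epsilon$ for all $g\in G_L$. Then $|z-a|\le p^2\epsilon$ for some $a\in L$. In particular, $C^{G_L}$ is the closure of $L$.

Since $\mathcal O_C$ is perfectoid, its completed cotangent complex is $\mathcal O_C[1]$. Hence $\Omega_{\overline K}^t\simeq\overline K/\mathcal O_{\overline K}$, and every proper submodule of it is bounded. The annihilator of $d\log\zeta_{p^m}$ is the different of $\mathbf Q_p(\zeta_{p^m})$, so
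$$p^j\,d\log\zeta_{p^m}=0\ \Longrightarrow\ j\ge m-1 .$$
Thus these elements generate $\Omega_{\overline K}^t$, and $T_p\Omega_{\overline K}[1/p]=C(1)$.

Put $\tau_K=T_p\Omega_K$. There are two cases.

- If $\Omega_K^t$ is bounded, then $\tau_K=0$. We say that $K$ is *of bounded type*.
- Otherwise $\Omega_K^t\otimes\mathcal O_{\overline K}=\Omega_{\overline K}^t$. By faithfully flat descent, $\Omega_K^t$ is $p$-divisible and $\tau_K$ is free of rank one over $\mathcal O_K$.

LEMMA 3.1.1. *Let $L/K$ be finite. If some $y\in L$ has trace $1$ and $|y|\le p^m$, with $m$ an integer, then $p^{m+2}\Omega_{L/K}=0$.*

*Proof.* Choose a basis $(e_i)$ of $L$ with $p^{-1}<|e_i|\le1$ and $|\sum a_ie_i|\ge p^{-1/2}\max|a_ie_i|$ for all $a_i\in K$. Let $(e_i^*)$ be the dual basis for the trace. The coordinate form $z\mapsto\mathrm{Tr}(e_i^*z)$ has norm at most $p^{3/2}$. Taking $z=y/e_i^*$ gives $|e_i^*|\le p^{m+2}$.

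Thus $p^{m+2}\sum e_i\otimes e_i^*$ lies in $\mathcal O_L\otimes_{\mathcal O_K}\mathcal O_L$. It annihilates the ideal $J$ of the diagonal and is congruent to $p^{m+2}$ modulo $J$. So $p^{m+2}$ kills $J/J^2$. $\square$

In particular, being of bounded type is insensitive to finite extensions. Let $K_\infty=K(\mu_{p^\infty})$, and let $\chi$ be the cyclotomic character.

LEMMA 3.1.2. (1) *If $K$ is of bounded type, then $C(n)^{G_K}=0$ for all $n\neq0$. Otherwise, $C(n)^{G_K}$ is a $K$-line for all $n$.*

(2) *The map $\Omega_K^f\otimes\mathcal O_{K_\infty}\to\Omega^f_{K_\infty}$ is injective with bounded cokernel.*

*Proof.* We first show:

$(*)$ *If $C(n)^{G_K}\ne0$ for some $n\neq0$, then $\Omega_{K_\infty/K}$ is bounded.*

By (3.1.1), we may assume that $K_\infty/K$ is infinite, and we may replace $K$ by a finite subextension. Choose $x\in C^\times$ with $gx=\chi(g)^{-n}x$ for all $g$. It lies in the closure of $K_\infty$. Enlarging $K$, we may assume that $\mathrm{Gal}(K_\infty/K)\simeq\mathbf Z_p$, with generator $\gamma$, and that $|x/x_0-1|<1$ for some $x_0\in K$. Then
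$$z=-\frac{\log(x/x_0)}{n\log\chi(\gamma)}$$
satisfies $\gamma z=z+1$.

Let $L$ be the subextension of degree $p^r$. For $g\in G_L$ we have $|gz-z|\le p^{-r}$. By Ax's theorem, $|z-a|\le p^{2-r}$ for some $a\in L$. The element
$$y=p^{-r}(\gamma-1)(z-a)=p^{-r}(1+a-\gamma a)$$
lies in $L$, has trace $1$, and satisfies $|y|\le p^2$. By (3.1.1), $p^4$ kills $\Omega_{L/K}$ for every $r$. This proves $(*)$.

If $\Omega_{K_\infty/K}$ is killed by $p^c$, then all the $p^c\,d\log\zeta_{p^m}$ lie in $\Omega_K^t\otimes\mathcal O_{K_\infty}$, so $K$ is not of bounded type. Conversely, if $K$ is not of bounded type, then $\tau_K$ provides a nonzero invariant in $C(1)$. Since $C^{G_K}=K$, this proves (1).

In (2), injectivity follows from that of $\Omega_K\otimes\mathcal O_{K_\infty}\to\Omega_{K_\infty}$. If $K$ is not of bounded type, the cokernel is bounded by $(*)$.

Suppose now that $K$ is of bounded type. By (1), $\chi$ has open image. After a finite extension we may assume that, for some $m_0$ and every $m\geq m_0$, the root $\zeta=\zeta_{p^m}$ has minimal polynomial $X^q-\zeta^q$ over $K$, with $q=p^{m-m_0}$. Let $p^c$ kill $\Omega_K^t$.

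If $y\in K(\zeta)$ has trace $1$ and $|y|\le p^j$, then (3.1.1) gives $p^{j+2+c}\,d\log\zeta=0$. So $j\ge m-c-3$. It follows that
$$|\mathrm{Tr}(x)|\le p^{c+4-m}|x|\qquad\text{for all }x\in K(\zeta).$$
Write $x=\sum_{0\le i<q}a_i\zeta^i$. Then $a_i=q^{-1}\mathrm{Tr}(x\zeta^{-i})$, so $|a_i|\le p^{c+4}|x|$. Hence $p^{c+4}\mathcal O_{K_\infty}\subset\mathcal O_K[\mu_{p^\infty}]$. As the $d\zeta$ are torsion, (2) follows. $\square$

3.2. *Restriction to a disc.* A *Gauss field* is the completion $K'$ of $C'(s)$ for the Gauss norm, where $C'$ is a complete algebraically closed extension of $\mathbf Q_p$. Denote $p$-adic completion by a hat. Since $\Omega_{C'}$ is $p$-divisible, we have $\widehat\Omega^f_{K'}=\mathcal O_{K'}\,ds$.

PROPOSITION 3.2.1. *For every nonzero $\omega\in\widehat\Omega_K^f$, there is an isometric embedding of $K$ in a Gauss field $K'$ such that $\omega$ has nonzero image in $\widehat\Omega_{K'}^f$.*

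*Proof.* Let $L=K_\infty$ and $F=\mathbf Q_p(\mu_{p^\infty})$. By (3.1.2)(2) and faithful flatness, $\omega$ remains nonzero in $\widehat\Omega_L^f$. The submodule $\Omega_F\otimes\mathcal O_L$ of $\Omega_L$ equals $\Omega_L^t$, as one checks over $\mathcal O_{\overline K}$. So the cotangent complex of $\mathcal O_L$ over $\mathcal O_F$ is the flat module $\Omega_L^f$.

Choose a spherically complete, algebraically closed field $C'\supset L$, and write $\mathcal O=\mathcal O_{C'}$. Over $C'$ the Hahn–Banach theorem holds (Ingleton's theorem, see [vR, Chapter 4]). For a torsion-free $\mathcal O$-module $P$, we apply it to the seminorm $\|v\|=\inf\{|a|:v\in aP\}$ on $P[1/p]$. This has two consequences.

First, $\omega$ is nonzero in the completion of $\Omega_L^f\otimes\mathcal O$. So there is an $\mathcal O_L$-linear form $\lambda:\widehat\Omega_L^f\to\mathcal O$ with $\lambda(\omega)\ne0$.

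Second, $\mathrm{Ext}^1_{\mathcal O_L}(\Omega_L^f,\mathcal O)=\mathrm{Ext}^1_{\mathcal O}(\Omega_L^f\otimes\mathcal O,\mathcal O)=0$. Indeed, in an extension $P$ of a torsion-free module by $\mathcal O$, the seminorm restricts to the absolute value on $\mathcal O$. So the identity of $\mathcal O$ extends to $P$.

The formula $x\mapsto x+\lambda(dx)s$ defines an $\mathcal O_F$-algebra map $\mathcal O_L\to\mathcal O[s]/s^2$. The obstructions to lifting it modulo the successive powers of $s$ lie in the above $\mathrm{Ext}^1$. It therefore lifts to $\mathcal O[[s]]$. Substituting $ps$ for $s$ gives
$$\mathcal O_L\to\mathcal O\langle s\rangle\subset\mathcal O_{K'} .$$
The resulting embedding $K\to K'$ is continuous, hence isometric. It sends $\omega$ to $h(s)\,ds$, where $h\in\mathcal O\langle s\rangle$ and $h(0)=p\lambda(\omega)\neq0$. $\square$

3.3. *Cocycles.* The $\mathrm{gr}^nR^j$ form a cosimplicial $K$-vector space, with $\mathrm{gr}^nR^0=C(n)$. For $c\in\mathrm{gr}^nR^1$, let $c(g)\in C(n)$ be its image under $s_g$. If $c$ is the coboundary of $b$, then $c(g)=gb-b$.

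PROPOSITION 3.3.1. *Let $n\ge1$, and let $c\in\mathrm{gr}^nR^1$ be a cocycle with $c(g)=0$ for all $g\in G_K$. Then $c=0$.*

*Proof.* Exterior powers of the cotangent complex commute with localization, and $p$ kills $\mathcal O_K/V$. So $\mathrm{gr}^nR^\bullet$ does not change if $V$ is replaced by $\mathcal O_K$. Assume $V=\mathcal O_K$.

*Cohomology of $\mathrm{gr}^nR^\bullet$.* By flat descent [BMS2, Theorem 3.1], this complex computes $(\bigwedge^n\Omega_K)^\wedge_p[-n][1/p]$, where the exterior power is derived. The exterior power has a finite filtration with graded pieces $\bigwedge^a\Omega_K^t\otimes\bigwedge^b\Omega_K^f$, for $a+b=n$.

If $K$ is of bounded type, the pieces with $a>0$ are killed by a power of $p$. Otherwise, the derived completion of $\Omega_K^t$ is $\tau_K[1]$. In that case the piece indexed by $(a,b)$ contributes $\tau_K^{\otimes a}\otimes(\bigwedge^b\Omega_K^f)^\wedge_p[1/p]$, in degree $b$ only. The filtration is increasing in $b$, so there are no connecting maps. In both cases we find, naturally in $K$,
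$$H^0=\tau_K^{\otimes n}[1/p],\qquad H^1=\tau_K^{\otimes(n-1)}\otimes\widehat\Omega_K^f[1/p],$$
with the convention $\tau_K^{\otimes0}=\mathcal O_K$.

*The class of $c$ vanishes.* Suppose that it does not. By (3.2.1), it remains nonzero over a suitable Gauss field $K'$, and the pullback of $c$ still vanishes on $G_{K'}$. So we may assume that $K$ is a Gauss field. Then $H^1$ is a $K$-line, and $t$ is defined over the field of constants.

Choose a system $s^\flat$ of $p$-power roots of $s$, with Kummer character $\kappa:G_K\to\mathbf Z_p$. The element
$$c_s=t^{n-1}\big(p_2[s^\flat]/p_1[s^\flat]-1\big)\in\mathrm{gr}^nR^1$$
is a cocycle, and $c_s(g)=\kappa(g)t^n$.

No $b\in C$ satisfies $gb-b=\kappa(g)$ for all $g$. Such a $b$ would lie in the closure of $K(s^{1/p^\infty})$. This field has the orthonormal basis $(s^a)$, for $a\in\mathbf Z[1/p]\cap[0,1)$, consisting of eigenvectors of $G_K$. The coefficient of $s^0$ in $gb-b$ is therefore zero, whereas $\kappa\neq0$.

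It follows that $c_s$ spans $H^1$, and that no nonzero multiple of $c_s$ is cohomologous to a cocycle vanishing on $G_K$. This is a contradiction.

*End of the proof.* Return to the original $K$. We now know that $c$ is the coboundary of some $b\in C(n)$, and $b$ is $G_K$-invariant. By (3.1.2)(1), the inclusion $H^0\subset C(n)^{G_K}$ is an equality, because both sides have the same dimension, $0$ or $1$. So $b\in H^0$ and $c=0$. $\square$

# 4. Crystalline lattices and prismatic $F$-crystals

We construct a Frobenius module over $\Delta^0$, then show that the descent datum supplied by the isocrystal is defined over $\Delta^1$.

4.1. *The module over $\Delta^0$.* This step is the gluing argument behind Fargues' theorem [SW2, Lectures 12–14].

Let $\mathcal Y=\operatorname{Spa}(\Delta^0,\Delta^0)\setminus\{p=[\varpi]=0\}$. Kedlaya proved that vector bundles on $\mathcal Y$ are equivalent to finite free $\Delta^0$-modules ([Ke, Theorems 2.7 and 3.8], [SW2, Proposition 14.2.6]). Let $\mathcal Y_{[a,b]}$ be the locus $|p|^b\le|[\varpi]|\le|p|^a$. We use the following standard facts.

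- Frobenius maps $\mathcal Y_{[a,b]}$ isomorphically onto $\mathcal Y_{[pa,pb]}$.
- The ring of $\mathcal Y_{[1,\infty]}$ is $D^0[1/p]$.
- For $b<\infty$, the ring of $\mathcal Y_{[a,b]}$ is unchanged if $C^+$ is replaced by $\mathcal O_C$, because $[\varpi]W(\mathcal O_C^\flat)\subset\Delta^0$.
- On $\mathcal Y_{(0,\infty)}$, the zeros of $t$ are simple. They are the divisors of the $\varphi^n(\xi)$, $n\in\mathbf Z$, and lie at the radii $p^{-n}$. The zeros of $\mu$ on $\mathcal Y_{[0,\infty)}$ are those with $n\le0$.

Put $B_{\max}=W(\mathcal O_C^\flat)\langle\xi/p\rangle[1/t]$. It contains $B_{\rm crys}$. Consider triples $(T,E,\iota)$, where $T$ is a finite free $\mathbf Z_p$-module, $E$ is a finite projective $D^0[1/p]$-module with $\varphi^*E\simeq E$, and $\iota:T\otimes B_{\max}\simeq E\otimes B_{\max}$ commutes with $\varphi$.

PROPOSITION 4.1.1. *The functor $M\mapsto(T(M),\ \varphi^*M\otimes D^0[1/p],\ \iota)$, with $\iota$ given by* (2.4.2), *is an equivalence from Frobenius modules over $\Delta^0$ to such triples. Moreover $M\otimes B_{\rm dR}^+=T(M)\otimes B_{\rm dR}^+$.*

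*Proof.* Fix a rational number $r$ with $1<r<p$. Given $M$, the formula (2.4.2) identifies $M$ with $T\otimes\mathcal O$ on $\mathcal Y_{[0,r]}$. This gives the last assertion. On $\mathcal Y_{[r,\infty]}$, the map $\varphi_M$ identifies $M$ with $E$. Thus $M$ is obtained by gluing these two bundles along $\mathcal Y_{[r,r]}$ by means of $\iota$.

Conversely, given a triple, perform this gluing; it makes sense because $t$ is invertible on $\mathcal Y_{[r,r]}$. Kedlaya's theorem gives a finite free module $M$. The bundle $\varphi^*E$ extends $E$ to $\mathcal Y_{[1/p,\infty]}$. Then $\varphi^*M$ is obtained by the same gluing, performed at the radius $r/p$. Between $r/p$ and $r$, the only zero of $t$ is that of $\xi$. We obtain $\varphi^*M[1/\xi]\simeq M[1/\xi]$, as well as $\varphi^*M\otimes D^0[1/p]=E$.

The ring of $\mathcal Y_{[0,r]}$ embeds in $W(C^\flat)$. Hence $T(M)=T$, and the trivialization (2.4.2) is the given one on $\mathcal Y_{[0,r]}$. So the two maps $\iota$ agree on $\mathcal Y_{[1,r]}$, and therefore over $B_{\max}$. The two constructions are functorial and mutually inverse. $\square$

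4.2. *The descent datum has no pole.* Fix a crystalline lattice $(T,\mathcal E,\iota)$. Let $M$ correspond to $(T,\mathcal E(D^0),\iota)$ under (4.1.1). Thus
$$M\otimes B_{\rm dR}^+=\Lambda,\qquad\varphi^*M\otimes B_{\rm dR}^+=\Xi.$$

Let $H=\operatorname{Hom}(p_2^*M,p_1^*M)$, a Frobenius module over $\Delta^1$. The descent datum of $\mathcal E$ over $D^1$ is a $\varphi$-invariant element $\beta\in\varphi^*H\otimes D^1[1/p]$. Set
$$\alpha=\varphi_H(\beta)\in H\otimes D^1[1/pd].$$
The element $\varphi(d)$ is $p$ times a unit of $D^1$, and the invariance of $\beta$ reads $\varphi^*\alpha=\beta$. Hence $\alpha=\varphi_H(\varphi^*\alpha)$.

PROPOSITION 4.2.1. *One has $\alpha\in H\otimes D^1[1/p]$.*

*Proof.* We have $\Xi/\xi\Xi=\mathcal E(V)\otimes_KC$. The images of the modules $\Xi\cap\xi^{-w}\Lambda$ form a $G_K$-stable filtration of this space. Since $C^{G_K}=K$, this filtration is defined over $K$. Choose a basis of $\mathcal E(V)$ adapted to it. Lift each vector of weight $w_a$ to an element $e_a\in\Xi\cap\xi^{-w_a}\Lambda$. Then $(e_a)$ is a basis of $\Xi$. Comparing determinants shows that $(\xi^{w_a}e_a)$ is a basis of $\Lambda$.

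Work modulo $F^N$, with $N$ larger than all the differences of weights. The descent datum of $\mathcal E$ over $R^1/F^N$ is given by a matrix:
$$p_2^*e_b=\sum_a\beta_{ab}\,p_1^*e_a .$$
This matrix is the identity modulo $F^1$, because the $e_a$ lift elements of $\mathcal E(V)$. Its image under $s_g$ is the matrix of $g$ on $\Xi$. As $\Lambda$ is $G_K$-stable,
$$\beta_{ab}(g)\in\xi^{w_a-w_b}B_{\rm dR}^+\qquad\text{whenever }w_a>w_b.$$

We prove by induction on $n\geq1$ that
$$\beta_{ab}\in F^{\min(n,\,w_a-w_b)}\qquad\text{whenever }w_a>w_b.$$
This holds for $n=1$. Assume it for $n$, and let $w_a-w_b>n$. Consider the cocycle relation
$$p_{13}^*\beta_{ab}=\sum_cp_{12}^*\beta_{ac}\cdot p_{23}^*\beta_{cb}.$$
For $c\notin\{a,b\}$, both factors lie in $F^1$, and their product lies in $F^{n+1}$. Indeed:

- if $w_c\ge w_a$, the second factor lies in $F^n$;
- if $w_c\le w_b$, the first factor lies in $F^n$;
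- otherwise, $\min(n,w_a-w_c)+\min(n,w_c-w_b)\ge n+1$.

The two remaining terms are congruent to $p_{23}^*\beta_{ab}$ and $p_{12}^*\beta_{ab}$ modulo $F^{n+1}$. So the class of $\beta_{ab}$ in $\mathrm{gr}^nR^1$ is a cocycle. It vanishes at every $g\in G_K$, since $w_a-w_b\geq n+1$. By (3.3.1) it is zero, which completes the induction.

By (2.3.2), the image of $\beta_{ab}$ in $D^1[1/p]/d^N$ is divisible by $d^{w_a-w_b}$ when $w_a>w_b$. Both pullbacks of $\xi$ generate $(d)$. So, over the $d$-adic completion of $D^1[1/p]$, the map $\beta$ sends $p_2^*\Lambda$ into $p_1^*\Lambda$. This says that $\alpha$ has no pole along $d$. $\square$

4.3. *The descent datum is bounded.*

PROPOSITION 4.3.1. *Let $(B,(d))$ be a prism with $B/d$ $p$-torsion-free, and let $H$ be a Frobenius module over $B$. If $\alpha\in H\otimes B\langle d/p\rangle[1/p]$ satisfies $\alpha=\varphi_H(\varphi^*\alpha)$, then $\alpha\in H[1/p]$.*

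*Proof.* Put $D_n=B\langle d^{p^n}/p\rangle$. Frobenius maps $D_n$ to $D_{n+1}$ and commutes with the restriction maps $D_{n+1}\to D_n$. After scaling, assume $\alpha\in H\otimes D_0$. Choose $h\geq0$ with $d^h\varphi_H(\varphi^*H)\subset H$.

Define $\alpha_0=\alpha$ and $\alpha_{n+1}=\varphi_H(\varphi^*\alpha_n)$. We claim that $\alpha_{n+1}$ lies in $H\otimes D_{n+1}[1/p]$ and restricts to $\alpha_n$. The assertion about restriction follows by induction from $\alpha=\varphi_H(\varphi^*\alpha)$. A priori $\alpha_{n+1}$ could have a pole along $d$. By (2.3.1)(1), such a pole would persist after restriction to $D_0$, so there is none.

Let $\Pi_n=d\,\varphi(d)\cdots\varphi^{n-1}(d)$. Since $\Pi_{n+1}=d\,\varphi(\Pi_n)$, induction gives
$$\Pi_n^h\,\alpha_n\in H\otimes D_n .$$
Modulo $p$, the element $\Pi_n$ equals $d^{(p^n-1)/(p-1)}$, and this exponent is at most $p^n$. So $\Pi_n$ divides some $f_n\in B$ with $f_n\equiv d^{p^n}\bmod p$. Then $D_n=B\langle f_n/p\rangle$ and $f_n^h\alpha_n\in H\otimes D_n$.

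Applying (2.3.1)(2) $h$ times, we get $p^h\alpha_n\in H\otimes D_n$. The exponent $h$ does not depend on $n$. By (2.3.1)(3), the compatible system $(p^h\alpha_n)$ comes from an element of $H$. $\square$

4.4. *The equivalence of categories.*

THEOREM 4.4.1. *The functor of* (2.4) *is an equivalence from prismatic $F$-crystals over $V$ to crystalline lattices over $V$.*

*Proof. Essential surjectivity.* Keep the notation of (4.2). By (4.2.1) and (4.3.1), $\alpha$ is a $\varphi$-invariant element of $H[1/p]$.

Its pullback by $s_g$ induces the action of $g$ on $\mathcal E(W(\mathcal O_C^\flat)\langle\xi/p\rangle)$. Since $\iota$ is equivariant, $\alpha(g)$ is therefore the action of $g$ on $T[1/p]$. This action preserves $T$. If $p^m\alpha\in H$ with $m>0$, then (2.2.1) gives $p^{m-1}\alpha\in H$. Hence $\alpha\in H$.

The element $\alpha$ satisfies the cocycle condition and restricts to the identity on the diagonal. Indeed $\beta$ does, and the maps $\Delta^j\to D^j[1/pd]$ are injective. So $\alpha$ is a descent datum, and $(M,\alpha)$ defines a prismatic $F$-crystal $\mathcal M$.

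By (2.4.1), the isocrystal of $\mathcal M$ has the same value on $D^0$ as $\mathcal E$, with the same Frobenius and the same descent datum. By (2.4.3), it is isomorphic to $\mathcal E$. By (4.1.1), we have $T(M)=T$, compatibly with the comparison isomorphisms. As these are equivariant, so is this identification. Thus the realization of $\mathcal M$ is $(T,\mathcal E,\iota)$.

*Full faithfulness.* Let $\mathcal M,\mathcal M'$ have values $M,M'$ on $\Delta^0$. By (4.1.1), a morphism between their realizations gives a unique compatible map $f:M\to M'$. It commutes with the descent data over $D^1[1/pd]$, because it comes from a morphism of isocrystals. It then commutes with them over $\Delta^1$, by injectivity. So $f$ descends to a morphism $\mathcal M\to\mathcal M'$.

This morphism induces the given map on $T$. It induces the given map of isocrystals by the uniqueness in (2.4.3). Finally, it is the only morphism with these properties, since a morphism of crystals is determined by its value on $\Delta^0$. $\square$

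# 5. $p$-divisible groups and finite group schemes

We specialize to the weights $0$ and $1$, and then examine when the representation determines the isocrystal.

5.1. *Weights $0$ and $1$.* We use the following results of Anschütz and Le Bras [AL, §4, in particular Theorem 4.74]. Over a quasi-syntomic ring, the prismatic Dieudonné functor is fully faithful and commutes with base change. Its values are prismatic $F$-crystals $\mathcal N$ with $I\mathcal N\subset\varphi^*\mathcal N\subset\mathcal N$. Over a perfectoid ring, every such $F$-crystal occurs.

Let $\mathcal M(G)$ be the dual of the prismatic Dieudonné crystal of $G$. Its étale realization is $T_pG$ [SW2, Theorem 14.4.1]. Its isocrystal is dual to the crystalline Dieudonné isocrystal of $G$ modulo $p$ [AL, §4].

THEOREM 5.1.1. *The functor sending $G$ to the realization of $\mathcal M(G)$ is an equivalence from $p$-divisible groups over $V$ to crystalline lattices over $V$ with weights in $\{0,1\}$.*

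*Proof.* The functor is fully faithful by [AL] and (4.4.1).

Let $\mathcal M$ be a prismatic $F$-crystal, with value $M$ on $\Delta^0$. Its weights lie in $\{0,1\}$ if and only if $\xi\Xi\subset\Lambda\subset\Xi$. Since $\Delta^0/\xi$ embeds in $C$, this is equivalent to
$$\xi M^\vee\subset\varphi^*M^\vee\subset M^\vee .$$
The condition is therefore satisfied by $\mathcal M(G)$.

Conversely, suppose that it holds. Then $M$ comes from a $p$-divisible group $G_0$ over the perfectoid ring $C^+$. By full faithfulness over $S^1$ and $S^2$, the descent datum of $M$ comes from a descent datum on $G_0$. It is effective modulo each $p^n$, by faithfully flat descent. Since $V$ is $p$-complete, we obtain a $p$-divisible group $G$ over $V$, and $\mathcal M(G)\simeq\mathcal M$. $\square$

Call a morphism of crystalline lattices an *isogeny* if it is invertible up to a power of $p$.

COROLLARY 5.1.2. *A finite $G_K$-module of $p$-power order extends to a finite flat group scheme over $V$ if and only if it is the cokernel of the map $T\to T'$ underlying an isogeny of crystalline lattices with weights in $\{0,1\}$.*

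*Proof.* By (5.1.1), these cokernels are exactly the generic fibres of kernels of isogenies of $p$-divisible groups over $V$. Such kernels are finite and flat. Conversely, since $V$ is local, every finite flat $p$-group scheme over $V$ is such a kernel, by Raynaud's theorem [BBM, 3.1.1]. $\square$

5.2. *Valuations of rank one.* Assume $V=\mathcal O_K$.

THEOREM 5.2.1. *The morphisms between two crystalline lattices are the $G_K$-equivariant maps $T\to T'$ which send $\Xi$ into $\Xi'$. If $K$ is of bounded type, every $G_K$-equivariant map has this property.*

*Proof.* Let $(M,\alpha)$ and $(M',\alpha')$ be the corresponding $F$-crystals. By Fargues' theorem [SW2, Theorem 14.1.1], a map $T\to T'$ sending $\Xi$ into $\Xi'$ comes from a unique map $f:M\to M'$ of Frobenius modules. The element
$$p_1^*f\circ\alpha-\alpha'\circ p_2^*f$$
is $\varphi$-invariant. If the map $T\to T'$ is equivariant, this element vanishes at every $g\in G_K$. It is then zero by (2.2.1), so $f$ descends. This proves the first assertion.

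For the second, let $n\geq0$ be minimal such that an equivariant map $T\to T'$ sends $\Xi$ into $\xi^{-n}\Xi'$. If $n>0$, the induced map $\Xi/\xi\Xi\to\xi^{-n}\Xi'/\xi^{1-n}\Xi'$ is a nonzero invariant element of
$$\operatorname{Hom}_K(\mathcal E(V),\mathcal E'(V))\otimes_KC(-n).$$
This contradicts (3.1.2)(1). $\square$

Discretely valued fields are of bounded type. Indeed, they are finite over the fraction field of a Cohen ring, and the module of differentials of a Cohen ring has no $p$-torsion. The completion of an algebraic extension of $\mathbf Q_p$ with bounded different is also of bounded type, because $\tau_K$ depends only on the completed cotangent complex.

*Example* 5.2.2. Let $K$ be the completion of the maximal tame extension of $\mathbf Q_p$. It is of bounded type, and
$$\mathcal O_K/p=\overline{\mathbf F}_p[u^a:a\in\mathbf Z_{(p)},\ a\geq0]/(u),$$
where $u^{1/e}$ is the class of $p^{1/e}$. Put $e_n=p^{2n}+1$ and
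$$q=\prod_{n\ge1}(1+p^{1/e_n})^{p^n}\in\varprojlim_N\mathcal O_K^\times/(\mathcal O_K^\times)^{p^N}.$$
By Kummer theory, $q$ defines an extension $G$ of $\mathbf Q_p/\mathbf Z_p$ by $\mu_{p^\infty}$ over $\mathcal O_K$.

Fix $m\geq0$. In $\mathcal O_K/p$, and up to $p^N$-th powers, $q^{p^m}$ equals
$$\prod_{1\le n<N-m}\big(1+u^{p^{n+m}/e_n}\big).$$
For large $N$, the smallest positive exponent in this product is $p^{N-1}/e_{N-m-1}$. It is less than $1$ and does not lie in $p^N\mathbf Z_{(p)}$. So the product is not a $p^N$-th power, and $G$ modulo $p$ does not split up to isogeny.

By the full faithfulness of [AL] over $\mathcal O_K/p$, the isocrystal of $G$ is not split. It is therefore not pulled back from $\overline{\mathbf F}_p$. By (5.2.1), $T_pG$ is associated with no isocrystal over $\overline{\mathbf F}_p$. Thus Theorem 1.1 would be false with constant isocrystals only, even for this $K$.
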